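\documentclass[10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{thmintro}{Theorem}
\newtheorem{conjintro}{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\bl}{\boldsymbol{\ell}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\font\russ=wncyr10
\def\sha{\hbox{\russ\char88}}

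\begin{document}
\title{On the size of Tate--Shafarevich groups of quadratic twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Delaunay's heuristics predict that every finite group has density zero among the Tate--Shafarevich groups of the rank zero quadratic twists of an elliptic curve. For a positive proportion of elliptic curves over $\Q$, and twists unramified at $2$ and at the bad primes, we prove this in a stronger form: the odd part of the Tate--Shafarevich group tends to infinity outside a set of twists of density zero. The proof rests on a congruence modulo $4$ between central $L$-values and squares of Pfaffians, obtained from determinants of Selmer complexes, and on a recurrence theorem for cubes in dense sets. We pass from $L$-values to groups by the Birch--Swinnerton-Dyer formula of a recent preprint of OpenAI.
\end{abstract}

\maketitle
\tableofcontents

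\section{Introduction}

In \cite{Del}, Delaunay proposed a probabilistic model for Tate--Shafarevich groups. In rank zero, each primary part has a limiting distribution in this model, but the whole group escapes to infinity. For quadratic twists, Smith \cite{Smi} has established the prediction for the $2$-primary part. In this paper we establish the escape to infinity for a large class of curves. We do so by studying the \emph{odd} part of the order of the group as a $2$-adic number.

\subsection{Main results}

\subsubsection{Delaunay's prediction}

Let $E/\Q$ be an elliptic curve of conductor $N$ and minimal discriminant $\Delta$. Let $\cD$ be the set of fundamental discriminants prime to $2N$, including $1$, ordered by absolute value. For $D\in\cD$ write $\chi_D$ for the quadratic character and $E^D$ for the twist.

\begin{conjintro}\label{conj}
For every $M$, the set of $D\in\cD$ such that $E^D$ has rank zero and $\#\sha(E^D/\Q)\leq M$ has density zero.
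\end{conjintro}

This also follows from the conjecture of Radziwi\l\l--Soundararajan \cite{RS15}, according to which $\#\sha(E^D/\Q)$ is typically $|D|^{1/2+o(1)}$ in rank zero.

\subsubsection{Results}

Throughout the paper we assume that
\begin{equation}\label{ss}
\text{$E$ is semistable, with good supersingular reduction at $2$,}\tag{ss}
\end{equation}
\begin{equation}\label{disc}
\text{$\Delta<0$, and $\ord_v(\Delta)$ is odd for every prime $v\mid N$.}\tag{disc}
\end{equation}
These conditions hold for $X_0(11)$ and for every curve $y^2+y=x^3+ax+b$ of negative squarefree discriminant. By the squarefree sieve of \cite{BS}, they hold for a positive proportion of all elliptic curves ordered by height. Put
\[
\sS(D):=\frac{L(E^D,1)}{\Omega(E^D)\,{\rm Tam}(E^D)}\in\Q,
\]
where $\Omega$ is the real N\'eron period and ${\rm Tam}$ is the product of the Tamagawa numbers.

\begin{thmintro}\label{thm:an}
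Assume \eqref{ss}, \eqref{disc}, and that
\begin{equation}\label{odd}
\text{$\sS(D_0)$ is a $2$-adic unit for some $D_0\in\cD$.}\tag{odd}
\end{equation}
Then for every $a\in\Q^\times$, the set of $D\in\cD$ with $\sS(D)=a$ has density zero.
\end{thmintro}

For $X_0(11)$, for example, \eqref{odd} holds because $\sS(1)=1/5$. To remove \eqref{odd} and to pass to Tate--Shafarevich groups we use \cite[Thm.~1.1]{OAI}, which states the following. \emph{If $A/\Q$ is an elliptic curve and $\Sel_{q^\infty}(A/\Q)$ has corank $r\leq1$ for some prime $q$, then $A$ has rank and analytic rank $r$, the group $\sha(A/\Q)$ is finite, and the full Birch--Swinnerton-Dyer formula holds for $A$.} That work is a recent preprint, and it enters only in the next deduction.

\begin{thmintro}\label{thm:main}
Assume \eqref{ss} and \eqref{disc}. Then Conjecture~\ref{conj} holds. Moreover, for every $M$ and all $D\in\cD$ outside a set of density zero, if $E^D$ has root number $+1$ then $\sha(E^D/\Q)$ is finite and its odd part has order greater than $M$.
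\end{thmintro}

\begin{proof}
The twists constructed in \cite[\S5]{MR}, which are unramified at $2N$, provide $D_0\in\cD$ with $\Sel_2(E^{D_0})=0$. So \eqref{odd} holds by \cite{OAI}. All but finitely many $E^D$ have trivial rational torsion, and for these $\sS(D)=\#\sha(E^D/\Q)$ whenever $\Sel_{2^\infty}(E^D)$ is finite. Hence Theorem~\ref{thm:an} implies Conjecture~\ref{conj}. By \cite[Thms.~1.2 and 1.5]{Smi}, the set of $D$ with root number $+1$ and $\#\Sel_{2^\infty}(E^D)>M'$ has upper density tending to $0$ as $M'\to\infty$. Applying Conjecture~\ref{conj} with the bound $MM'$ gives the second claim.
\end{proof}

Thus almost every even twist is the Jacobian of a genus one curve of odd period that violates the Hasse principle. We do not treat curves outside \eqref{ss} and \eqref{disc}, and we obtain no rate of growth.

\subsection{Outline of the proofs}

Call a prime $q\nmid 2N$ \emph{orderly} if $a_q(E)$ is odd, as in \cite{KN}. Letting $j$ orderly prime factors of $D$ each take two values gives a cube of $2^j$ discriminants. The values of $\sS$ on a suitable cube form an element of a group ring $\Z_2[H]$, with $H\cong(\Z/2)^j$. The proof of Theorem~\ref{thm:an} has three ingredients.
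\begin{itemize}
\item[(A)] This element is congruent modulo $4$ to $w\Pf(B)^2$. Here $B$ is an alternating matrix over $\F_2[H]$ indexed by a few Kolyvagin primes dividing $D$, and the unit $w$ does not change when those primes vary within fixed classes. (See Proposition~\ref{prop:mod4}.)
\item[(B)] As the Kolyvagin primes vary, $B$ is equidistributed. (See Proposition~\ref{prop:equi}.)
\item[(C)] When the entries of $B$ are non-units, every dense set contains a cube on which $\Pf(B)^2\not\equiv0\pmod4$. (See Proposition~\ref{prop:cube}.)
\end{itemize}
For odd $a$, the theorem follows from (A) and (B) by a character sum estimate. For even $a$ that estimate fails, because a square modulo $4$ loses too much information about an even Pfaffian, and (C) takes its place. For (A) we first show that Mazur--Tate elements generate the determinants of $2$-adic Selmer complexes, with no loss of a power of $2$.

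\subsection{Comparison to previous works}

\subsubsection{On Conjecture~\ref{conj}}

Smith's theorem gives $\sha(E^D/\Q)[2]\neq0$ for about $58\%$ of the even twists. It also shows that the $2$-primary part is bounded in probability, so Conjecture~\ref{conj} is really a statement about the odd part. The first and second moments of $L$-values \cite{Li} give $\gg X/\log X$ twists with $|D|\leq X$ and $\sS(D)$ large, and under GRH one gets a positive proportion \cite{RS24}. For curves with a $3$-isogeny, \cite{BKLS} produces elements of order $3$ for a positive proportion of twists. None of these results reaches density one.

\subsubsection{On the methods}

Cubes of twists, and symbols that govern their top differences, are due to Smith \cite{Smi}, who used them to control Cassels--Tate pairings. Congruences between twisted $L$-values in group rings go back to \cite{MT} and are developed in \cite{KN}. The argument for Proposition~\ref{prop:imc} is that of Burns--Greither \cite{BG}. Following OpenAI, Burungale--Tian \cite{BT} apply it to quadratic twists, assuming that a $\mu$-invariant vanishes and allowing a bounded power of $2$. The leading coefficient in (A) is a group ring version of Kurihara's numbers \cite{Kur}, and we extract its Tamagawa factors by descent of determinants, as Castella--Sano \cite[\S2.3]{CS} do at odd primes. The estimate (B) is a bilinear sum of the kind treated in \cite{FIMR}, and (C) uses the cylinder intersections of \cite{BNS}.

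\section{A congruence for central values}

\subsection{Preliminaries}

\subsubsection{Galois representations and primes}

Let $T=T_2E$ and $W=E[2]$. Fix a basis $e_1,e_2$ of $T$ with dual basis $e_1^*,e_2^*$, and let $\rho:G_\Q\to{\rm GL}_2(\Z_2)$ be the resulting representation. By \eqref{ss}, $W$ is irreducible under $G_{\Q_2}$. By \eqref{disc}, inertia at $v\mid N$ maps onto a conjugate of $\left(\begin{smallmatrix}1&\Z_2\\0&1\end{smallmatrix}\right)$. Two opposite conjugates generate ${\rm SL}_2(\Z_2)$, so $\rho$ is surjective. We also have $\Q(\sqrt\Delta)=\Q(\sqrt{-N})$. Since $\Delta<0$, the module $T$ is free over $\Z_2[G_{\mathbb R}]$, so the real place contributes nothing to the duality theorems below.

For $p\nmid2N$ put $d_p=\dim W^{{\rm Frob}_p}$, and put $d(D)=\sum_{p\mid D}d_p$. The orderly primes are those with $d_p=0$, and the local cohomology of $W$ vanishes at them.

Let $u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. A prime $\ell\nmid 2N$ is a \emph{Kolyvagin prime of level $k$} if it has a Frobenius element $F_\ell$, which we fix, with $\rho(F_\ell)\equiv u\pmod{2^k}$. Then $\ell\equiv1\pmod{2^k}$ and $\bigl(\frac{-N}{\ell}\bigr)=-1$. Let $\tau_\ell$ generate tame inertia, so that $F_\ell\tau_\ell F_\ell^{-1}=\tau_\ell^\ell$. A local cocycle $x$ with values in $T/2^k$ has $x(\tau_\ell)\in\langle e_1\rangle$. Evaluating cup products on the tame relation shows that, for a suitable choice of $\tau_\ell$, the local Tate pairing is
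\begin{equation}\label{eq:tate}
\langle x,x'\rangle_\ell=e_1^*x(\tau_\ell)\cdot e_2^*x'(F_\ell)+e_2^*x(F_\ell)\cdot e_1^*x'(\tau_\ell).
\end{equation}
Let $\log_\ell:(\Z/\ell)^\times\to\Z/2^k$ be the character taking the image of $\tau_\ell$ to $1$.

We regard all the groups $\Sel_2(E^D)$ as subgroups of $\rH^1(\Q,W)$. At $p\nmid D$ the Kummer condition of $E^D$ is that of $E$, and for odd such $p$ it is the unramified condition. At $p\mid D$ it meets the unramified condition trivially (see \cite[\S2]{MR}). For Kolyvagin primes $\ell_1,\dots,\ell_n$ dividing $D$, we write $\Sel^\flat(D;\ell_1,\dots,\ell_n)$ for the group obtained from $\Sel_2(E^D)$ by imposing the unramified condition at each $\ell_r$ instead.

\subsubsection{Mazur--Tate elements}

The N\'eron lattice is $\Z\omega_1+\Z\overline\omega_1$, with ${\rm Im}\,\omega_1>0$ and ${\rm Re}\,\omega_1>0$. Put $\Omega^\pm=\omega_1\pm\overline\omega_1$. For a primitive Dirichlet character $\chi$ with Gauss sum $g(\chi)$, put
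\[
\sL(\chi)=g(\overline\chi)L(E,\chi,1)/\Omega^{\chi(-1)}.
\]
If the conductor of $\chi$ is prime to $N$ and $w_E$ is the root number, then
\begin{equation}\label{eq:fe}
\sL(\chi)=w_E\,\chi(-N)\,\sL(\overline\chi).
\end{equation}
The N\'eron lattice of $E^D$ is $D^{-1/2}$ times that of $E$, and its Tamagawa number at $p\mid D$ is $2^{d_p}$. Hence
\begin{equation}\label{eq:S}
\sL(\chi_D)=2^{d(D)}c(D)\,\sS(D),
\end{equation}
where $c(D)$ is an odd integer depending only on the values $\chi_D(v)$ for $v\mid N$.

Let $m$ be squarefree and prime to $2N$. Let $K_m$ be the maximal $2$-extension of $\Q$ in $\Q(\mu_m)$, and put $G_m=\Gal(K_m/\Q)=\prod_{p\mid m}G_p$ and $R_m=\Z_2[G_m]$. Write $[a]$ for the element of a Galois group corresponding to an integer $a$. For $p\mid m$ put
\[
P_p=a_p-[p]-p[p]^{-1},\qquad P_p^\flat=a_p-[p]-[p]^{-1}\qquad\text{in }R_{m/p}.
\]
By Hasse's bound, $P_p$ is not a zero-divisor. Define $\Theta_m\in R_m[1/2]$ by
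\[
\chi(\Theta_m)=\sL(\chi)\prod_{p\mid m,\ p\nmid{\rm cond}(\chi)}\chi(P_p)
\]
for all characters $\chi$ of $G_m$. Using $P_p^\flat$ instead gives the element of \cite{MT}.

\subsubsection{Selmer complexes}

Let $\Sigma$ be the set of places dividing $2Nm\infty$, and let $G_\Q$ act on $T_m=T\otimes R_m$ through $\rho$ and the tautological character. The complex $\RG(\Q_2,T_m)$ is a free module of rank two in degree one. Put $\mathcal O=\mathcal O_{K_m}\otimes\Z_2$, which is free over $R_m$ on the trace $\zeta$ of a primitive $m$-th root of unity. By \eqref{ss}, the formal logarithm identifies $\rH^1_f(\Q_2,T_m)$ with $2\mathcal O$. Therefore $\rH^1_f$ is a free summand of rank one, compatible with change of $m$, and
\begin{equation}\label{eq:exp}
\exp^*:\rH^1(\Q_2,T_m)/\rH^1_f\xrightarrow{\ \sim\ }\tfrac12\mathcal O\cdot\omega_E .
\end{equation}

Let $\mathcal C_m$ be the Selmer complex \cite{Nek} of $T_m$ with this condition at $2$, the unramified condition at $v\mid N$, and no condition at $p\mid m$. By \eqref{disc}, the unramified condition commutes with base change. Since $\rH^0(\Q,W)=0$, Poitou--Tate duality and the Euler characteristic formula show that $\mathcal C_m$ is represented by a square matrix in degrees $1$ and $2$. We write $\det\mathcal C_m$ for its determinant, defined up to a unit.

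At a good prime $p$ unramified in $K_m$, the quotient of the local complex by the unramified one is $[T_m\xrightarrow{{\rm Frob}_p-p}T_m]$. So, up to a unit,
\begin{equation}\label{eq:norm}
\det\mathcal C_{mp}\mapsto P_p\det\mathcal C_m,\qquad \Theta_{mp}\mapsto P_p\Theta_m\qquad\text{under }R_{mp}\to R_m.
\end{equation}

\begin{lemma}\label{lem:tam}
Let $\cR$ be the group ring over $\Z_2$ of a finite abelian $2$-group, and let $\Psi:R_m\to\cR$ be a $\Z_2$-algebra homomorphism. Let $D_1\mid m$, and suppose that at each $p\mid D_1$ the character $\Psi$ restricts to a ramified character $G_{\Q_p}\to\{\pm1\}$. Let $\mathcal C'$ be obtained from $\mathcal C_m\otimes^{\mathbf L}\cR$ by imposing $\tau_{\leq1}\RG(\Q_p,T\otimes\cR)$ at these primes. Then $\mathcal C'$ is represented by a square matrix, and up to a unit
\[
\Psi(\det\mathcal C_m)=2^{d(D_1)}\det\mathcal C'.
\]
The group $\rH^1(\mathcal C'\otimes^{\mathbf L}\F_2)$ is the Selmer group of $W$ with the Kummer condition of the twist by $\Psi$ at $p\mid D_1$, no condition at the other $p\mid m$, and the Kummer condition of $E$ elsewhere. The group $\rH^2(\mathcal C'\otimes^{\mathbf L}\F_2)$ surjects onto $\bigoplus_{p\mid m,\,p\nmid D_1}\rH^2(\Q_p,W)$.
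\end{lemma}

\begin{proof}
At $p\mid D_1$ the local complex is a base change from $\Z_2$. Over $\Z_2$, its $\rH^1$ is the group of local $2$-power torsion points of the twist, and its $\rH^2$ is the dual group $(\Z/2)^{d_p}$. So there is an exact triangle
\[
\mathcal C'\to\mathcal C_m\otimes^{\mathbf L}\cR\to(\cR/2)^{d(D_1)}[-2].
\]
After tensoring with $\F_2$, each local condition is bijective on $\rH^0$, and is injective on $\rH^1$ with the stated image. Moreover $\rH^2(G_\Sigma,W)\to\bigoplus_{v\in\Sigma}\rH^2(\Q_v,W)$ is surjective. This gives the last two claims, and shows that $\mathcal C'\otimes^{\mathbf L}\F_2$ is acyclic outside degrees $1$ and $2$. The triangle then gives the formula.
\end{proof}

\subsubsection{Kato's Euler system}

Let $\Q_\infty/\Q$ be the cyclotomic $\Z_2$-extension, with group $\Gamma$, and put $\Lambda_m=R_m[[\Gamma]]$. Choose $c,d>1$ prime to $6m$ and congruent to $1$ modulo $N$, and put $\mathfrak f=(c^2-c[c]^{-1})(d^2-d[d]^{-1})\in\Lambda_m$.

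\begin{thm}[Kato]\label{thm:kato}
There is a class $z_m\in\rH^1(G_\Sigma,T\otimes\Lambda_m)$, given by compatible classes $z_F\in\rH^1(F,T)$ for $K_m\subset F\subset K_m\Q_\infty$, with the following properties.
\begin{itemize}
\item[(i)] For every character $\chi$ of $\Gal(F/\Q)$,
\[
\sum_\sigma\chi(\sigma)\,\sigma\exp^*(z_F)=\chi(\mathfrak f)\,\frac{L_\Sigma(E,\chi,1)}{\Omega^{\chi(-1)}}\,\omega_E .
\]
\item[(ii)] The class $z_1$ is the bottom class of an Euler system for $T$.
\item[(iii)] The module $\rH^2(G_\Sigma,T\otimes\Lambda_m)$ is torsion. At each height one prime not containing $2$, its length is at most the index of $\mathfrak f^{-1}z_m$ in $\rH^1(G_\Sigma,T\otimes\Lambda_m)$.
\end{itemize}
\end{thm}

\begin{proof}
See \cite[(8.1.3), Thms.~6.6 and 9.7, Ex.~13.3, Thms.~12.4 and 12.5(3)]{Kato}. These allow $p=2$, and the last two are applied to the twists of $E$ by the characters of $G_m$.

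We spell out the normalization in (i). As $W$ is irreducible, we may identify Kato's lattice with $\rH^1(E(\mathbb C),\Z_{(2)})$. It is generated by his symbols $\delta(f,1,\xi)$ with $\xi\in{\rm SL}_2(\Z)$, by \cite[Thm.~13.6]{Kato}. Let $\gamma,\overline\gamma$ be the basis dual to $\omega_1,\overline\omega_1$. Write $\gamma$ as a $\Z_{(2)}$-combination of symbols, and take the same combination of zeta elements. The period of $\omega_E$ is $\omega_1\gamma+\overline\omega_1\overline\gamma$, whose $\pm$-part is $\Omega^\pm\gamma^\pm$. So Kato's formula reads as in (i).
\end{proof}

\subsection{The determinantal main conjecture at $2$}

\begin{lemma}\label{lem:mu}
The group $\rH^2(G_\Sigma,W\otimes\F_2[[\Gamma]])$ is finite.
\end{lemma}

\begin{proof}
Every prime is finitely decomposed in $\Q_\infty$, so we may take $m=1$. Let $f$ be the newform of $E$, and for $r\in\mathbb P^1(\Q)$ put
\[
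\{r\}=\frac{2}{\Omega^+}\,{\rm Re}\Bigl(2\pi i\int_{i\infty}^rf(z)\,dz\Bigr).
\]
The Manin constant is odd \cite{AU} and $W$ is irreducible. Hence $\{r\}\in\Z_{(2)}$, and $\gamma\mapsto\{\gamma\infty\}\bmod2$ is a nonzero homomorphism on $\Gamma_0(N)$. It is nonzero on $\Gamma_1(N)$, because a homomorphism factoring through $(\Z/N)^\times$ has Hecke eigenvalues $q+1$, whereas orderly primes exist.

We claim that $\{r\}$ is odd for some $r\in\Z[1/2]$ (compare \cite{KS}). Suppose not. Every $g\in\Gamma_0(N;\Z[1/2])$ is a product $\gamma b$ with $\gamma\in\Gamma_0(N)$ and $b$ upper triangular, so $\{g0\}-\{g\infty\}=\{b0\}$ is even. The common parity of $\{g0\}$ and $\{g\infty\}$ is therefore unchanged when $g$ is multiplied on the right by an upper or lower unipotent element of this group. These elements generate $\Gamma_1(N;\Z[1/2])$, by \cite{Vas,Lie}. So $\{\gamma\infty\}$ is even on $\Gamma_1(N)$, a contradiction.

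For $n\geq2$ put
\[
\theta_n=\sum_{a\in(\Z/2^n)^\times/\pm1}\{a/2^n\}[a]^{-1},
\]
and view $\theta_n\bmod2$ in $\F_2[t]/(t^{2^{n-2}})$. Since $a_2$ is even, the Hecke relation gives $\{2r\}\equiv\{r/2\}+\{(r+1)/2\}\pmod 2$. With the claim, this shows that some $\theta_n$ is nonzero modulo $2$. It also shows that if $\theta_n$ has $t$-adic order $o_n<2^{n-2}$, then $o_{n+2}=o_n+2^{n-2}$. For even $\varphi$ of conductor $2^n$ we have $\varphi(\theta_n)=\pm\sL(\varphi)$, and $\varphi(t)$ has valuation $2^{3-n}$. Hence $\ord_2\sL(\varphi)\to2/3$ as $n\to\infty$ through one parity class.

Now suppose that the lemma fails. Then the dual strict Selmer group over $\Q_\infty$ has positive $\mu$-invariant. By \cite[Thm.~2.3.3]{Rub}, its characteristic ideal divides the index of $z_1$, provided that $W$ is irreducible over $\Q_\infty$ and some element of $G_{\Q(\mu_{2^\infty})}$ has coinvariants on $T$ free of rank one. Both conditions hold, as $\rho$ is surjective. The module $\rH^1(G_\Sigma,T\otimes\Lambda_1)$ is the kernel of a map of free modules, hence free. So $z_1$ is divisible by $2$.

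By Honda theory \cite[\S2]{Spr}, there is a point of $E(\Q_2(\mu_{2^n}))$ whose logarithm is a $\Z_2^\times$-multiple of $\zeta_{2^n}$ modulo $\Q_2(\mu_{2^{n-1}})$. Pair the conjugates of its trace to the real subfield with $z_1$. Theorem~\ref{thm:kato}(i) gives
\[
\varphi(\mathfrak f)\prod_{v\mid N}(1-a_v\varphi(v)v^{-1})\cdot\sL(\varphi)\equiv0\pmod2 .
\]
The valuation of the factors in front of $\sL(\varphi)$ tends to $0$, and $2/3<1$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:imc}
Assume \eqref{odd}. Then $\Theta_m=\det\mathcal C_m$ up to a unit of $R_m$, for every $m$. In particular $\ord_2\sS(D)\geq\dim\Sel_2(E^D)$, and $\sS(D)$ is a $2$-adic unit if and only if $\Sel_2(E^D)=0$.
\end{prop}

\begin{proof}
Represent $\RG(G_\Sigma,T\otimes\Lambda_m)$ by a matrix $\Lambda_m^{b+1}\to\Lambda_m^b$, and let $\mathbf c\in\rH^1$ be its vector of signed maximal minors. Write $z_m=\mathfrak f\lambda\mathbf c$, with $\lambda$ in the total ring of fractions. By Theorem~\ref{thm:kato}(iii), $\lambda$ is regular at the height one primes not containing $2$.

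There is one other height one prime, with quotient $\F_2[[\Gamma]]$. At that prime $\mathfrak f$ is a unit, and so is some coordinate of $\mathbf c$, by Lemma~\ref{lem:mu}. As $\Lambda_m$ is Cohen--Macaulay, $\lambda\in\Lambda_m$.

Specialize to the trivial character of $\Gamma$ and apply \eqref{eq:exp}, using the basis $\zeta\omega_E/2$. Up to a unit, $\mathbf c$ maps to the determinant of the Selmer complex with a condition only at $2$, which is $\det\mathcal C_m\cdot\prod_{v\mid N}(v-a_v[v])$. The Euler factor at $2$ is $\frac12(2-a_2[2]+[2]^2)$, which is half of a unit. So by Theorem~\ref{thm:kato}(i), $z_m$ maps to a unit times $\mathfrak f\,\Theta_m\prod_{v\mid N}(v-a_v[v])$. Cancelling non-zero-divisors gives $\Theta_m=\lambda_m\det\mathcal C_m$ with $\lambda_m\in R_m$.

Suppose $D_0\mid m$, and evaluate at $\chi_{D_0}$. By \eqref{eq:S}, \eqref{eq:norm} and Lemma~\ref{lem:tam}, $\chi_{D_0}(\lambda_m)$ divides $\sS(D_0)$. Hence $\lambda_m$ is a unit of the local ring $R_m$. The case of general $m$ follows from \eqref{eq:norm}. Finally, taking $\Psi=\chi_D$ and $m=|D|$ in Lemma~\ref{lem:tam} shows that $\sS(D)$ is a unit times the determinant of a matrix whose kernel modulo $2$ is $\Sel_2(E^D)$.
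\end{proof}

\subsection{Descent computations}\label{subsec:descent}

From now on we assume \eqref{odd}.

A \emph{$j$-cube} $C$ in a product $Y_1\times\dots\times Y_J$ is a family of points
\[
q^\epsilon=(q_1^{\epsilon_1},\dots,q_j^{\epsilon_j},q_{j+1},\dots,q_J),\qquad\epsilon\in\{0,1\}^j,
\]
where superscripts are labels. Let $H_j\cong(\Z/2)^j$ have basis $h_1,\dots,h_j$. We identify $\Q_2[H_j]$ with the functions of $\epsilon$ by $h_i\mapsto(-1)^{\epsilon_i}$. A function $f$ on the product then restricts to an element $f_C\in\Q_2[H_j]$, whose coefficient at $h_1\cdots h_j$ is
\[
\partial f_C=2^{-j}\sum_\epsilon(-1)^{|\epsilon|}f(q^\epsilon).
\]

Let $n\geq2$ be even and $k\geq2n+4$. Consider $D_1\in\cD$, a $j$-cube $C$ of tuples of primes, and disjoint finite sets $Z_1,\dots,Z_n$ of Kolyvagin primes of level $k$ not dividing $D_1$. Put $\psi_i=\chi_{q_i^0q_i^1}$. For $\bl\in\prod Z_r$, let $D_{\epsilon,\bl}$ be the product of $D_1$, the entries of $q^\epsilon$, and $\ell_1\cdots\ell_n$. We call these data \emph{admissible} if:
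\begin{itemize}
\item[(a)] the primes in $C$ are distinct, orderly, congruent to $1$ modulo $4$, and prime to $D_1$;
\item[(b)] each $\psi_i$ is trivial at the primes dividing $ND_1$ and at the primes of each $Z_r$;
\item[(c)] on each $Z_r$, the functions $\ell\mapsto\log_\ell(p)$ for $p\mid ND_1$, and $\ell\mapsto(\frac q\ell)$ for $q$ in $C$, are constant;
\item[(d)] $\Sel^\flat(D_{\epsilon,\bl};\bl)=0$.
\end{itemize}
By (a)--(c), the local conditions in (d) do not depend on $\epsilon$ or $\bl$.

Let $G_\Q$ act on $W_j=W\otimes\F_2[H_j]$ through $\rho$ and $(\psi_1,\dots,\psi_j)$. The local conditions in (d) extend to $W_j$: use those of $\mathcal C_m$ at $2N$, and extend scalars at $p\mid D_1$. The resulting Selmer complex is acyclic, by (d) and Nakayama's lemma. So for each $\ell\in\bigcup Z_r$ there is a unique class $x_\ell\in\rH^1(\Q,W_j)$ that satisfies these conditions away from $\ell$ and has $x_\ell(\tau_\ell)=e_1$. Define a matrix $B=B_{C,\bl}$ over $\F_2[H_j]$ by
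\[
B_{rr'}=e_2^*\,x_{\ell_{r'}}(F_{\ell_r})\quad(r\neq r'),\qquad B_{rr}=0.
\]
The same definition applies to any finite group of quadratic characters that are ramified only at orderly primes and satisfy (b). By uniqueness, it is compatible with passing to a smaller group of characters. Note also that the square of an element of $\F_2[H_j]$ is well defined modulo $4$.

\begin{prop}\label{prop:mod4}
For admissible data, the matrices $B_{C,\bl}$ are alternating. There is a unit $w\in\Z_2[H_j]$, independent of $\bl$, such that the function $\sS_{C,\bl}:\epsilon\mapsto\sS(D_{\epsilon,\bl})$ lies in $\Z_2[H_j]$ and
\[
\sS_{C,\bl}\equiv w\cdot\Pf(B_{C,\bl})^2\pmod{4\Z_2[H_j]}.
\]
\end{prop}

\begin{proof}
\emph{Step 1: a deformation.} Let $D_2$ be the product of $D_1$ and the entries of $q^0$. By Chebotarev's theorem in Kummer extensions of $\Q(W,\mu_{2^k})$, we can choose new orderly primes $s_1,\dots,s_n\equiv1\pmod{2^k}$ and surjections $\log_{s_r}:(\Z/s_r)^\times\to\Z/2^k$ such that:
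\begin{itemize}
\item $\log_{s_r}(p)=-\log_{\ell}(p)$ for $p\mid D_1$ and $\ell\in Z_r$;
\item the character $\chi_0=\chi_{D_2s_1\cdots s_n}$ is trivial at every prime of $\bigcup Z_r$.
\end{itemize}
These choices are independent of $\bl$. The twist of $E$ by $\chi_0$ has trivial $2$-Selmer group, by (d). So $\sL(\chi_0)\neq0$ by Proposition~\ref{prop:imc}, and $w_E\chi_0(-N)=1$.

Let $m_0$ be the product of $|D_1|$, the primes in $C$, and the $s_r$, and let $m=m_0\ell_1\cdots\ell_n$. Put
\[
\cR=\Z_2[H_j][\sigma_1,\dots,\sigma_n]/(\sigma_r^{2^k}-1),\qquad t_r=\sigma_r-1,\qquad I=(t_1,\dots,t_n),\qquad\mathfrak a=(2^{n+2})+I^{n+2}.
\]
Since $k\geq2n+4$, the norm elements $\nu_r=\sum_{i<2^k}\sigma_r^i$ lie in $\mathfrak a$.

Let $\Psi:R_m\to\cR$ be the product of $\chi_0$, the character $G_m\to H_j$, and the characters $\sigma_r^{\log_{\ell_r}+\log_{s_r}}$. At $\sigma_1=\dots=\sigma_n=-1$ it specializes to $\epsilon\mapsto\chi_{D_{\epsilon,\bl}}$. At $p\mid D_1$ it restricts to $\chi_0$, so Lemma~\ref{lem:tam} provides a complex $\mathcal C'$.

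Define $\Theta_m^\flat$ like $\Theta_m$, but with $P_p^\flat$ in place of $P_p$ at the orderly primes. For such $p$, the element $P_p$ is a unit. The change multiplies $\Theta_m$ by $1+(p-1)\mathbf e_p[p]^{-1}P_p^{-1}$, where $\mathbf e_p$ is the idempotent of $G_p$, and this is a unit of $R_m$. By Proposition~\ref{prop:imc},
\[
\vartheta:=2^{-d(D_1)}\Psi(\Theta_m^\flat)
\]
is a unit multiple of $\det\mathcal C'$.

\emph{Step 2: a matrix for $\mathcal C'$.} By (d), $\rH^1(\mathcal C'\otimes^{\mathbf L}\F_2)$ has dimension $n$, so $\mathcal C'$ has a minimal model $M:\cR^n\to\cR^n$. The tame relation shows that the local complex at $\ell_r$ is $T_\cR\to T_\cR^2\to T_\cR$, where $T_\cR=T\otimes\cR$. A cochain of degree one is the pair $(\alpha,\beta)$ of its values at $\tau_{\ell_r}$ and $F_{\ell_r}$, and the second differential is
\[
(\alpha,\beta)\mapsto A_r\alpha-t_r\beta,\qquad A_r=\Psi(F_{\ell_r})\rho(F_{\ell_r})-1-2^{-k}(\ell_r-1)\nu_r .
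\]
The upper right entry $y_r$ of $A_r$ is a unit. Put $\pi_r=e_2^*-y_r^{-1}(A_r)_{22}\,e_1^*$. Then $\pi_rA_r=E_re_1^*$, where $E_r=-y_r^{-1}\det A_r$.

Represent localization at $\ell_r$ by a map of complexes, with components $(\alpha_r,\beta_r)$ in degree one. By (d) and Lemma~\ref{lem:tam}, we may use the $e_1^*\alpha_r$ as coordinates in degree one and the $\pi_r$ as coordinates in degree two. In these coordinates
\[
M={\rm diag}(E_r)-{\rm diag}(t_r)\,\widetilde B,
\]
where $\widetilde B$ has rows $\pi_r\beta_r$. Write $\vartheta=\lambda\det M$ with $\lambda\in\cR^\times$.

Modulo $I$ we have $\Psi(F_{\ell_r})=1$ and $E_r=\ell_ry_r^{-1}(a_{\ell_r}-1-\ell_r)$. Compare this with \eqref{eq:norm} and cancel the nonzero integers $a_{\ell_r}-1-\ell_r$. We obtain
\[
\lambda\equiv\vartheta_0\pmod{(2^k)+I},
\]
where $\vartheta_0\in\Z_2[H_j]^\times$ is $2^{-d(D_1)}$ times the image of $\Theta^\flat_{m_0}$. In particular $\vartheta_0$ does not depend on $\bl$.

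Modulo $(2^k)+I$ we have $M=0$ and $\pi_r=e_2^*$. So the basis vectors give global classes with values in $T\otimes(\Z/2^k)[H_j]$, and these reduce modulo $2$ to the $x_{\ell_r}$. This module is self-dual, because $H_j$ has exponent $2$, and the local conditions away from the $\ell_r$ are isotropic. Global reciprocity and \eqref{eq:tate} show that $\widetilde B$ is skew-symmetric modulo $(2^k)+I$. It is therefore alternating modulo $(2^{k-1})+I$, and it reduces to $B$.

Finally, $\det A_r\equiv(\Psi(F_{\ell_r})-1)^2\pmod{\mathfrak a}$, so $E_r\in I^2+\mathfrak a$. Hence
\begin{equation}\label{eq:lead}
\vartheta\equiv\kappa\,t_1\cdots t_n+U(t)\pmod{\mathfrak a},\qquad\kappa\equiv\vartheta_0\Pf(B)^2\pmod4,
\end{equation}
where $\kappa\in\Z_2[H_j]$ and $U$ is a form of degree $n+1$.

\emph{Step 3: the functional equation.} Let $\iota$ be the involution $\sigma_r\mapsto\sigma_r^{-1}$, and put $b_r=\log_{\ell_r}(-N)+\log_{s_r}(-N)$. This is odd, and its class modulo $4$ does not depend on $\bl$.

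At a character of $\cR$ with all $\sigma_r\neq1$, the only Euler factors in $\vartheta$ are the symmetric ones $P_p^\flat$. So \eqref{eq:fe} gives $\iota(\vartheta)=\prod\sigma_r^{-b_r}\cdot\vartheta$ modulo $(\nu_1,\dots,\nu_n)$, and hence in
\[
\cR/\mathfrak a=(\Z/2^{n+2})[H_j][t_1,\dots,t_n]/I^{n+2}.
\]
Since $\iota(t_r)=-t_r+t_r^2-\cdots$, the terms of degree $n+1$ give
\[
2U(t)=\kappa\,t_1\cdots t_n\sum_r(b_r-1)t_r .
\]
Setting all $t_r=-2$ in \eqref{eq:lead}, we get
\begin{equation}\label{eq:value}
2^{-n}\vartheta|_{t=-2}\equiv\kappa-2U(1,\dots,1)\equiv\Bigl(1-\sum_r(b_r-1)\Bigr)\vartheta_0\Pf(B)^2\pmod4 .
\end{equation}

By \eqref{eq:S}, the left side of \eqref{eq:value} is the function
\[
\epsilon\mapsto\sS(D_{\epsilon,\bl})\cdot c(D_{\epsilon,\bl})\prod_p\bigl(a_p-2\chi_{D_{\epsilon,\bl}}(p)\bigr),
\]
where $p$ runs over the $s_r$ and the $q_i^{1-\epsilon_i}$. The number $c(D_{\epsilon,\bl})$ is an odd constant. The factor at $s_r$ lies in $1+2\Z_2[H_j]$. The factor at $q_i^{1-\epsilon_i}$ has the form $\frac{1+h_i}2v+\frac{1-h_i}2v'$ with $v,v'\in1+2\Z_2[H_j]$, so it is also a unit of $\Z_2[H_j]$.

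It remains to see that these factors do not depend on $\bl$. For the $q_i$ this follows from (c). For the $s_r$ it follows if $(\frac{\ell}{s_r})$ is constant on each $Z_{r'}$. We arrange this in Step~1 by taking $(\frac\ell{s_1})=\chi_{D_2}(\ell)$ and $(\frac\ell{s_r})=1$ for $r>1$. The proposition now follows from \eqref{eq:value}.
\end{proof}

\section{The distribution of central values}

\subsection{Preliminaries}

We first show that a typical discriminant has enough Kolyvagin primes of moderate size. Fix the level $k$.

Let $F$ be the cubic field fixed by $u\bmod2$. For a Kolyvagin prime $\ell$, the element $F_\ell$ is a Frobenius at the prime $\mathfrak l$ of $F$ of degree one. Let $x\in\rH^1(\Q,W)$ satisfy the Kummer conditions at the primes dividing $2N$, and let $d>0$ be squarefree and prime to $2N$. Then
\[
\eta_{x,d}=(-1)^{e_2^*x}\cdot\chi_{\Q(\sqrt d)}
\]
is a quadratic character of $G_F$. Its \emph{support} is the product of the primes $p\nmid2N$ that divide $d$ or at which $x$ ramifies. There are $O(8^{\omega(m)})$ pairs $(x,d)$ of support $m$, and their characters have conductor of norm $O(m^3)$.

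If $(x,d)\neq(0,1)$, then $\eta_{x,d}$ is nontrivial on $G_L$, where $L=\Q(E[2^k])$. Indeed, suppose that $x$ is inflated from ${\rm GL}_2(\Z/2^k)$. Being unramified at $N$, it is a coboundary on each of the two elementary subgroups, and a single coboundary matches it on both. So $x$ vanishes on ${\rm SL}_2(\Z/2^k)$, and $x=0$. Thus a nonzero $x$ maps $G_L$ onto $W$, and then $e_2^*x$ is not invariant under conjugation. The case $x=0$ is clear.

\begin{lemma}\label{lem:linnik}
Fix $K\geq1$. Let $(\log X)^{300}\leq Q\leq X$, and let $\Ex_Q\eta$ be the mean of $\eta(\mathfrak l)$ over the Kolyvagin primes in $(Q,(1+1/K)Q]$. Then
\[
\sum_{m\leq X}\frac1m\sum_{\substack{\eta\neq1\\ {\rm supp}\,\eta=m}}|\Ex_Q\eta|\ll_K(\log Q)^{-3}.
\]
\end{lemma}

\begin{proof}
For $m\leq(\log Q)^{30}$, use the Siegel--Walfisz form of Chebotarev's theorem for fields of bounded degree \cite{LO,Sta}.

For $m\in(R,2R]$ with $R\geq(\log Q)^{30}$, we use Linnik's method. Put $s=\lceil6\log R/\log Q\rceil$. The large sieve over $F$ \cite{Hux} states that
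\[
\sum_{\eta}\Bigl|\sum_{{\rm N}\mathfrak b\leq V}c_{\mathfrak b}\eta(\mathfrak b)\Bigr|^2\ll(V+V_0^2)\sum|c_{\mathfrak b}|^2,
\]
where $\eta$ runs over primitive ray class characters with conductor of norm at most $V_0$. Applied to $(\Ex_Q\eta)^s$, it gives $\sum_\eta|\Ex_Q\eta|^{2s}\leq O(s\log Q)^s$. There are $O(R\log^7R)$ characters, and $R^{1/s}\geq\min(R,Q^{1/12})$. By H\"older's inequality, this range contributes
\[
\ll(\log RQ)^8\bigl(R^{-1/2}+Q^{-1/24}\bigr).
\]
Summing over dyadic $R$ completes the proof.
\end{proof}

\begin{prop}\label{prop:select}
Fix $n_0$, $K\geq2$ and $A\geq300$. Put $y=(\log X)^A$ and let $y'\geq y^K$. Let $\Sel^*(D)$ be $\Sel_2(E^D)$ with no condition at the least Kolyvagin prime factor of $D$ exceeding $y'$, if there is one. For large $X$, the number of $D\in\cD$ with $|D|\leq X$ such that
\begin{itemize}
\item $\dim\Sel_2(E^D)\leq n_0$, and
\item some nonzero class of $\Sel^*(D)$ is unramified at all Kolyvagin primes in $(y,y^K]$
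\end{itemize}
is $O(X/\sqrt{\log K})$, with a constant depending only on $E$, $k$ and $n_0$.
\end{prop}

\begin{proof}
Let $\mu\asymp\log K$ be the sum of $1/\ell$ over the Kolyvagin primes in $(y,y^K]$. Cover this range by $O_K(\log y)$ consecutive intervals as in Lemma~\ref{lem:linnik}. We discard the $D$ that
\begin{itemize}
\item have more than $K$ Kolyvagin prime factors in the range,
\item have no orderly prime factor above $z=\exp\sqrt{\log X}$, or
\item satisfy $\sum_Q\sum_{\eta\neq1,\ {\rm supp}\,\eta\mid D}|\Ex_Q\eta|>1/\log y$.
\end{itemize}
By Markov's inequality, the sieve and Lemma~\ref{lem:linnik}, there are $O(\mu X/K)+o(X)$ of these.

Write $D=\pm D_1p_0\ell_1\cdots\ell_t$, where $p_0$ is the largest orderly prime factor and the $\ell_i$ are the Kolyvagin prime factors in the range. Let $V$ be the group obtained from $\Sel^*(D)$ by imposing the unramified condition at each $\ell_i$ instead. For fixed $D_1$, it depends only on the vector $\mathbf b=(\chi_{D/D_1}(p))_{p\mid D_1}$. The kernel of
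\[
V\to\F_2^t,\qquad x\mapsto(e_2^*x(F_{\ell_i}))_i
\]
consists of the classes of $\Sel^*(D)$ unramified at all $\ell_i$. So for the $D$ being counted, this map is not injective, and $\dim V\leq t+n_0+1$.

Fix $D_1$ and $p_0$, and let each $\ell_i$ range over one interval. By Fourier inversion and the third condition above, the following holds up to $o(1)$ in total variation: the symbols $(\frac p{\ell_i})$ for $p\mid D_1$, and the functionals $x\mapsto e_2^*x(F_{\ell_i})$ on classes with support dividing $D_1$, are uniform and independent. For $t\geq1$, the proportion of tuples counted is therefore at most $\pi_t+o(1)$, where
\[
\pi_t=\Ex_{\mathbf b}\bigl[\mathbf 1_{\dim V\leq t+n_0+1}\min(1,2^{\dim V-t})\bigr]
\]
with $\mathbf b$ uniform. Put $\pi_0=1$. Then $\sum_t\pi_t\leq n_0+4$, whatever the distribution of $\dim V$.

Now sum over $p_0$ by Chebyshev's bound, and then over the intervals. Since $(1+1/K)^t\leq e$, the count for a given $D_1$ is
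\[
\ll\frac{X}{|D_1|\log(X/|D_1|)}\sum_{t\leq K}\frac{\mu^t}{t!}(\pi_t+o(1))\ll\frac{X}{|D_1|\log(X/|D_1|)}\cdot\frac{e^\mu}{\sqrt\mu}.
\]

Here $|D_1|\leq X/z$. Moreover $D_1$ has no Kolyvagin prime factor in $(y,y^K]$ and no orderly prime factor above $X/|D_1|$. By the upper bound sieve, if $z\ll2^i\leq\sqrt X$ then there are $\ll2^{-i}Xe^{-\mu}(i/\log X)^{1/3}$ such $D_1$ with $|D_1|\asymp2^{-i}X$. Similarly, those with $|D_1|\leq\sqrt X$ satisfy $\sum1/|D_1|\ll e^{-\mu}\log X$. The total is $O(X/\sqrt\mu)$.
\end{proof}

\subsection{Equidistribution of the matrix $B$}

\begin{prop}\label{prop:equi}
There is a constant $c_0=c_0(j)$ with the following property. Consider admissible data with $\omega(D_1)\leq2\log\log X$ and $Z_r\subset(Q_r,2Q_r]$. Suppose that the primes in $C$ are at most $Q_1$, that $Q_{r+1}\geq Q_r^{c_0}$, and that $Q_n\leq X$. Then every nontrivial character $\mathbf e$ of the additive group of alternating matrices over $\F_2[H_j]$ satisfies
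\[
\sum_{\bl}\mathbf e(B_{C,\bl})\ll_{j,n}(\log X)^{c_0}\,Q_1^{-1/2}\,Q_1\cdots Q_n .
\]
\end{prop}

\begin{proof}
Choose $r<r'$ such that $\mathbf e$ involves $B_{r'r}$, through a nonzero linear form $\xi$ on $\F_2[H_j]$. Fix all the primes except $\ell=\ell_r$ and $\ell'=\ell_{r'}$. Every other entry depends on at most one of these two. So it suffices to bound
\[
\sum_{\ell,\ell'}\alpha_\ell\,\alpha'_{\ell'}\,\eta_\ell(\mathfrak l'),\qquad\eta_\ell=(-1)^{\xi e_2^*x_\ell},\qquad|\alpha_\ell|,|\alpha'_{\ell'}|\leq1 .
\]
Here $\eta_\ell$ is a quadratic character of the field $F'=F(\sqrt{q_i^0q_i^1}:i\leq j)$, and $\mathfrak l'$ is the prime of $F'$ of degree one determined by $F_{\ell'}$.

Divide $Z_r$ into classes according to the restrictions of $x_\ell$ to the inertia groups at $p\mid D_1$. There are at most $4^{2^j\omega(D_1)}=(\log X)^{O_j(1)}$ classes. Consider one class, and a prime $\ell_0$ in it. The characters $\eta_\ell\eta_{\ell_0}$ are unramified above $D_1$. So their conductors, like the discriminant of $F'$, have size $Q_r^{O_j(1)}$.

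These characters are distinct. Indeed, $x_\ell(g\tau_\ell g^{-1})=ge_1$, and these vectors span $W_j$. So $\eta_\ell$ is ramified above $\ell$, while the other characters $\eta_{\tilde\ell}$ are not.

Absorb $\eta_{\ell_0}(\mathfrak l')$ into $\alpha'_{\ell'}$, apply Cauchy--Schwarz in $\ell'$, and extend the sum over $\mathfrak l'$ to all ideals of $F'$ with a smooth weight. By the convexity bound for Hecke $L$-functions, each off-diagonal term is $\ll Q_r^{O_j(1)}Q_{r'}^{1/2}$. The square of the sum over the class is therefore
\[
\ll Q_rQ_{r'}^2(\log X)^{O_j(1)}+Q_r^{O_j(1)}Q_{r'}^{3/2}.
\]
This gives the result for $c_0$ large.
\end{proof}

\subsection{Cubes in dense sets}

Let $Y=Y_1\times\dots\times Y_J$ be a product of finite sets. Repeated use of Cauchy--Schwarz gives the box inequality \cite{BNS}. If $|\phi_i|\leq1$ and $\phi_i$ does not depend on the $i$-th coordinate, then
\begin{equation}\label{eq:box}
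\bigl|\Ex_{y}\,\phi(y)\phi_1(y)\cdots\phi_j(y)\bigr|^{2^j}\leq\Ex_C\prod_\epsilon\mathsf c^{|\epsilon|}\phi(y^\epsilon),
\end{equation}
where $C$ runs over $j$-cubes and $\mathsf c$ is complex conjugation. In particular the right side is nonnegative.

Call $f:Y\to\Z_2$ \emph{integral} if $f_C\in\Z_2[H_J]$ for every $J$-cube $C$. Then $f_C\in\Z_2[H_j]$ for every $j$-cube, and $f_C\bmod2$ does not depend on the last $J-j$ coordinates. If $f$ is constant modulo $2^j$ on a $j$-cube $C$, with $j\geq1$, then Fourier inversion gives
\begin{equation}\label{eq:clean}
f_C\equiv f(y^0)+\partial f_C\cdot\prod_{i\leq j}(1+h_i)\pmod2 .
\end{equation}

\begin{lemma}\label{lem:rec}
Let $\delta>0$ and $r\geq0$, and choose $J_0\geq2$ with $2^{1-J_0}<\delta/4$. There is $\varepsilon>0$ with the following property. Let $J\geq J_0$, let $\mathcal A\subset Y$ have density at least $\delta$, and let $f_0,\dots,f_r$ be integral. Suppose that $\Ex_C(-1)^{\partial f_{0,C}}\leq\varepsilon$ over $j$-cubes, for each $2\leq j\leq J_0$. Then for some $2\leq j\leq J_0$, a proportion at least $\varepsilon$ of the $j$-cubes $C$ satisfy
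\[
C\subset\mathcal A,\qquad\text{every $f_i$ is constant modulo $2^j$ on $C$},\qquad\partial f_{0,C}\text{ is odd}.
\]
\end{lemma}

\begin{proof}
Suppose not. All bounds below depend only on $\delta$, $r$ and $J_0$. Call a function on $Y$ \emph{$j$-simple} if it is determined by boundedly many functions, each taking boundedly many values and each independent of one of the first $j$ coordinates.

Fix $j$. Let $C(y,z)$ be the $j$-cube with initial vertex $y$ and with $y_i^1=z_i$. Fix a point $z^*$, and put $g_j(y)=\partial f_{0,C(y,z^*)}\bmod2$. This depends only on $y_1,\dots,y_j$, and
\[
\partial f_{0,C}\equiv\sum_\epsilon g_j(y^\epsilon)\pmod 2
\]
for every $j$-cube $C$. By \eqref{eq:box}, the correlation of $(-1)^{g_j}$ with any $j$-simple function bounded by $1$ is $O(\varepsilon^{2^{-j}})$.

Colour $y$ by the vector $(f_i(y)\bmod2^j)_i$. By integrality, the colour of $y$ is determined by the colours of the other vertices of $C(y,z^*)$. So the colour is $j$-simple. Call a cube \emph{good} if it lies in $\mathcal A$ and is monochromatic. For $y\in\mathcal A$, let $p(y)$ be the proportion of $z$ for which $C(y,z)$ is good.

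By \eqref{eq:box}, the points $y\in\mathcal A$ of one colour with $p(y)<\varepsilon_1$ have density at most $\varepsilon_1^{2^{-j}}$. Choose $\varepsilon_1$ so that the total over all colours is at most $\delta/8J_0$. Then choose $L$ with $(1-\varepsilon_1)^L\leq\delta/8J_0$, and pick $z^{(1)},\dots,z^{(L)}$ at random.

Given $y$, take the first cube $C(y,z^{(l)})$ whose vertices with $\epsilon\neq0$ all lie in $\mathcal A$ and have the colour of $y$. Let $c_j(y)$ be the sum of $g_j$ over those vertices, or $0$ if there is no such cube. The function $c_j$ is $j$-simple. For $y\in\mathcal A$ we have $c_j(y)=g_j(y)$, unless none of the $L$ cubes is good or one of them is good with $\partial f_0$ odd. So for some choice of the $z^{(l)}$, the exceptions have density at most $\delta/4J_0+L\varepsilon\leq\delta/2J_0$.

It follows that the set where $g_j=c_j$ for all $2\leq j\leq J_0$ has density at least $\delta/2$. Its density equals
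\[
\Ex\prod_{j=2}^{J_0}\frac{1+(-1)^{g_j+c_j}}2 .
\]
Expand the product, and in a nonconstant term let $j$ be the largest index that occurs. The functions $g_i$ for $i<j$ and $c_i$ for $i\leq j$ are $j$-simple, so the term has mean $O(\varepsilon^{2^{-j}})$. The density is therefore $2^{1-J_0}+O(\varepsilon^{2^{-J_0}})$, which is less than $\delta/2$ for small $\varepsilon$. This is a contradiction.
\end{proof}

Let $n\geq2$ be even, and let $b=(b_e)$ be a family of integral functions on $Y$, indexed by the pairs $e\subset\{1,\dots,n\}$. For a $j$-cube $C$, let $B_C$ be the alternating matrix over $\F_2[H_j]$ with entries $b_{e,C}$. For $i<j$, let $B_C^{[i]}$ be its coefficient at $h_{i+1}\cdots h_j$, which is a matrix over $\F_2[H_i]$.

We call $b$ \emph{$\varepsilon$-uniform} if $\Ex_C(-1)^{\Xi(B_C^{[i]})}\leq\varepsilon$ for all $0\leq i<j\leq J$ and all nonzero $\F_2$-linear forms $\Xi$. By \eqref{eq:box}, this mean is nonnegative, even after fixing the first $i$ pairs of coordinates.

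\begin{prop}\label{prop:cube}
For each $\delta>0$ and all sufficiently large $J$, there is $\varepsilon>0$ with the following property. Suppose that $b$ is $\varepsilon$-uniform, that all its values are even, and that $\mathcal A\subset Y$ has density at least $\delta$. Then for some $j\leq J$, a proportion at least $\varepsilon$ of the $j$-cubes $C$ satisfy $C\subset\mathcal A$ and $\Pf(B_C)^2\not\equiv0\pmod4$.
\end{prop}

\begin{proof}
We first prove an extension statement. Let $(G_e)$ be polynomials over $\F_2$ in the matrix entries. Suppose that a proportion $\delta'>0$ of the $i$-cubes $C$ lie in $\mathcal A$ and have $G_e(B_C)\neq0$ for some $e$. Suppose also that $J$ is large and $\varepsilon$ is small in terms of $n$, $i$ and $\delta'$. We claim that for some bounded $j\geq i+2$, a positive proportion of the $j$-cubes $C'$ lie in $\mathcal A$ and satisfy
\begin{equation}\label{eq:step}
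B_{C'}=B_C+\mathbf nB',\qquad\sum_eG_e(B_C)B'_e\neq0 .
\end{equation}
Here $\mathbf n=\prod_{i<l\leq j}(1+h_l)$, the cube $C$ is the initial $i$-face of $C'$, and $B'=B_{C'}^{[i]}$. The bound and the proportion depend only on $n$, $i$ and $\delta'$.

To see this, fix the first $i$ pairs of coordinates, which determine $B_C$. For a proportion at least $\delta'/2$ of these choices, some $G_e(B_C)$ is nonzero and the remaining coordinates with $C\subset\mathcal A$ have density at least $\delta'/2$. Choose a linear form $\xi$ on $\F_2[H_i]$ such that
\[
\Xi:B'\mapsto\xi\Bigl(\sum_eG_e(B_C)B'_e\Bigr)
\]
is nonzero. The coefficients of the $b_{e,C}\in\Z_2[H_i]$ are integral functions of the remaining coordinates. Take these as $f_1,\dots,f_r$, and let $f_0$ be an integer combination of them that lifts $\Xi$. By uniformity and Markov's inequality, Lemma~\ref{lem:rec} applies for at least half of our choices. Together with \eqref{eq:clean}, it gives \eqref{eq:step}.

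Now put $G=\Pf\cdot\partial\Pf/\partial b_{12}$. The monomial $b_{23}b_{34}\cdots b_{n1}$ (read $b_{12}$ if $n=2$) has coefficient $1$ in $G$. This is because the path $2,3,\dots,n,1$ is, in exactly one way, the union of a perfect matching of $\{1,\dots,n\}$ and a perfect matching of $\{3,\dots,n\}$. Differentiate $G$ successively with respect to these $n-1$ variables. The last derivative has constant term $1$. Since $b$ is even, that derivative is nonzero on every $0$-cube.

As $\mathbf n^2=0$ modulo $2$, every polynomial $P$ satisfies
\[
P(B_C+\mathbf nB')=P(B_C)+\mathbf n\sum_e\frac{\partial P}{\partial b_e}(B_C)\,B'_e .
\]
So the extension statement passes from the nonvanishing of a partial derivative of $P$ to the nonvanishing of $P$. After $n-1$ applications, a positive proportion of the cubes $C$ of some bounded dimension lie in $\mathcal A$ and have $G(B_C)\neq0$.

Apply the statement once more, with $G_e=\Pf\cdot\partial\Pf/\partial b_e$. Since $j\geq i+2$, we have $\mathbf n^2=2^{j-i}\mathbf n\equiv0\pmod4$. Hence
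\[
\Pf(B_{C'})^2\equiv\Pf(B_C)^2+2\mathbf n\sum_eG_e(B_C)B'_e\pmod4,
\]
and the coefficient of $h_{i+1}\cdots h_j$ on the right is nonzero modulo $4$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:an}}

Let $\mathcal A=\{D\in\cD:\sS(D)=a\}$. Suppose that for some $\delta>0$ and arbitrarily large $X$, it has at least $\delta X$ elements with $|D|\leq X$. By Proposition~\ref{prop:imc}, $a\in\Z_2$, and for $D\in\mathcal A$
\[
\dim\Sel_2(E^D)\leq n_0:=\max(2,\ord_2a).
\]
This dimension is even, because $L(E^D,1)\neq0$ implies that $E^D(\Q)$ and $\sha(E^D/\Q)$ are finite \cite{Kato}. It is zero exactly when $a$ is a unit. Put $k=2n_0+4$.

\emph{Step 1: choice of primes.} Choose $K$ large in terms of $\delta$ and $n_0$, and put $\delta_1=\delta/(20n_0K^{n_0})$. Choose $J$ such that $2^{1-J}<\delta_1$ and Proposition~\ref{prop:cube} applies with density $\delta_1/4$ for all even $n\leq n_0$.

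Next choose disjoint intervals $U_1<\dots<U_J<V_1<\dots<V_{n_0}$ whose endpoints are fixed powers of $\log X$. We start at $(\log X)^A$, with $A$ large in terms of $J$ and $n_0$. The $U_i$ are taken so long that all but $\delta X/10$ of the $D$ have an orderly prime factor congruent to $1$ modulo $4$ in each of them; let $q_i$ be the least one in $U_i$. We take $V_r=(y_r,y_r^K]$, with gaps large enough for Proposition~\ref{prop:equi}.

By the sieve and Proposition~\ref{prop:select}, at least $\delta X/2$ of our $D$ also satisfy the following: $\omega(D)\leq2\log\log X$; there are between $1$ and $K$ Kolyvagin prime factors in each $V_r$; and $D$ is not counted in Proposition~\ref{prop:select} for any $V_r$, where for $V_1$ we take $y'=y_2$. For such $D$ we choose Kolyvagin prime factors $\ell_r\in V_r$, for $r\leq n$, with
\begin{equation}\label{eq:flat}
\Sel^\flat(D;\ell_1,\dots,\ell_n)=0 .
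\end{equation}

If $a$ is not a unit, let $n=\dim\Sel_2(E^D)$. Choose the $\ell_r$ successively so that $x\mapsto(e_1^*x(\tau_{\ell_r}))_r$ is an isomorphism $\Sel_2(E^D)\to\F_2^n$. By reciprocity, a class in $\Sel^\flat$ is then locally trivial at every $\ell_r$. So it lies in the kernel of this isomorphism, which proves \eqref{eq:flat}.

If $a$ is a unit, let $n=2$, and let $\ell_2$ be the least Kolyvagin prime factor in $V_2$. The group $\Sel^\flat(D;\ell_2)\subset\Sel^*(D)$ has dimension at most one, and its dimension is odd by the parity formula \cite[Thm.~3.9]{KMR}. Choose $\ell_1\in V_1$ at which its generator ramifies. The same reciprocity argument gives \eqref{eq:flat}.

\emph{Step 2: a dense product set.} For at least $10\delta_1X$ of these $D$, the number $n$ is the same, and so is the position of each $\ell_r$ among the Kolyvagin prime factors in $V_r$. Use these positions to write any discriminant with enough prime factors as
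\[
D=D_1\,q_1\cdots q_J\,\ell_1\cdots\ell_n .
\]
Partition these discriminants according to $D_1$, the intervals of ratio $2^{1/(J+n)}$ containing the $q_i$ and $\ell_r$, and the values $(\frac p{q_i})$ and $\log_{\ell_r}(p)$ for $p\mid ND_1$. Each part is a product
\[
Y\times Z=Y_1\times\dots\times Y_J\times Z_1\times\dots\times Z_n .
\]

Define the \emph{volume} of a part to be the product of the left endpoints of its intervals. The parts that contain one of our $D$ lie in $[-2X,2X]$. Their total volume is $O(X(\log X)^{c_1})$, with $c_1$ independent of $A$. Hence there is a part in which $\mathcal A$ has density at least $\delta_1$, whose cardinality is at least its volume divided by $(\log X)^{c_1+1}$, and which contains one of our $D$. Fix it. Condition \eqref{eq:flat} then holds throughout this part.

Since $A$ is large, each $\#Y_i$ tends to infinity, so cubes with some $q_i^0=q_i^1$ are negligible. For any other $j$-cube $C$ in $Y$, let $Z(C)$ be the set of $\bl\in Z$ at whose entries all the $\psi_i$ are trivial. It is a disjoint union of boundedly many products, each of which gives admissible data. On each of them, Proposition~\ref{prop:equi} gives
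\begin{equation}\label{eq:equi}
\sum_{\bl}\mathbf e(B_{C,\bl})=o(\#Z)\qquad(\mathbf e\neq1),
\end{equation}
uniformly in $C$.

For fixed $\bl$, the symbols $(\frac{q_i}{\ell_r})$ divide $Y$ into at most $2^{nJ}$ products, which we call \emph{cells}. A cube $C$ lies in a cell exactly when $\bl\in Z(C)$.

\emph{Step 3: the case where $a$ is a unit.} Let $2\leq j\leq J$, and let $\phi_0$ be a character of $\Z_2$ of exact order $2^{j+2}$. Put $\phi(D)=\phi_0(\sS(D))$ if $\sS(D)$ is a unit, and $\phi(D)=0$ otherwise. By Proposition~\ref{prop:mod4},
\[
\prod_\epsilon\mathsf c^{|\epsilon|}\phi(D_{\epsilon,\bl})=\Phi(B_{12}),\qquad\Phi(\beta)=\mathbf 1_{\beta\in\F_2[H_j]^\times}\cdot\phi_0\bigl(2^j\,\partial(w\beta^2)\bigr),
\]
where $\partial$ takes the coefficient of $h_1\cdots h_j$, and $w$ is constant on each admissible product.

Adding $\sum_{h\in H_j}h$ to a unit $\beta$ changes $w\beta^2$ by $2\sum h$ modulo $4$, and so changes the sign of $\Phi$. Thus $\Phi$ has mean zero, and \eqref{eq:equi} gives $\sum_{\bl\in Z(C)}\Phi(B_{12})=o(\#Z)$. Applying \eqref{eq:box} on each cell, and then H\"older's inequality, shows that $\phi$ has mean $o(1)$ on $Y\times Z$.

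Now expand the condition $\sS(D)\equiv a\pmod{2^{J+2}}$ in characters. Only the eight characters of order dividing $8$ can contribute. So $\mathcal A$ has density at most $2^{1-J}+o(1)<\delta_1$ in $Y\times Z$, a contradiction.

\emph{Step 4: the case where $a$ is not a unit.} Here $\ord_2a\geq n\geq2$. Fix $\bl$ and a cell $Y'$. Let $H$ be the dual of the group generated by the characters $\chi_{qq'}$ with $q,q'$ in the same factor of $Y'$. The construction of \S\ref{subsec:descent} gives a matrix over $\F_2[H]$. Lift its entries above the diagonal to $\Z_2[H]$. Fix $q^*\in Y'$, and for $q\in Y'$ evaluate the lifts at $\prod_i\chi_{q_i}\chi_{q_i^*}$. This gives a family $b$ of integral functions on $Y'$ with $B_C=B_{C,\bl}$ for every cube $C$ of distinct primes.

If $\mathcal A$ contains one of the discriminants $D$ selected in Step~2 in this cell, then all the values of $b$ are even. Indeed, by \eqref{eq:flat} the classes $x_{\ell_r}$ for the trivial group form a basis of the Selmer group with no condition at the $\ell_r$. This group has dimension $n$, so it equals $\Sel_2(E^D)$. For $r\neq r'$, the class $x_{\ell_{r'}}$ is then unramified at $\ell_r$ and satisfies the Kummer condition there, so it is locally trivial.

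We may assume that the density $\delta_1$ in Step~2 is attained by the selected discriminants, since those are the ones that were counted. Discard the cells of size less than $2^{-nJ-2}\delta_1\#Y$; they make up a proportion at most $\delta_1/4$ of $Y\times Z$. The means defining uniformity are nonnegative, and by \eqref{eq:equi} they average to $o(1)$ over $\bl$ and the remaining cells. Hence there are $\bl$ and a remaining cell in which the selected discriminants have density at least $\delta_1/4$ and on which $b$ is $o(1)$-uniform.

For large $X$, Proposition~\ref{prop:cube} now gives a cube $C$ of distinct primes with
\[
\sS_{C,\bl}=a\qquad\text{and}\qquad\Pf(B_{C,\bl})^2\not\equiv0\pmod4 .
\]
Since $4\mid a$, this contradicts Proposition~\ref{prop:mod4}, and the proof is complete. \qed

\end{document}
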